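\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{co}[thm]{Corollary}
\newtheorem{dt}[thm]{Definition}
\newtheorem{re}[thm]{Remark}
\def\C{\mathbb C}
\def\P{\mathbb P}
\def\OO{\mathcal O}
\def\II{\mathcal I}
\def\NN{\mathcal N}
\def\HH{\mathcal H}
\def\TT{\mathcal T}
\def\MM{\overline{\mathcal M}}
\def\m{\mathfrak m}
\def\db{\bar\partial}
\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}
\def\Ext{\mathrm{Ext}}
\def\tr{\mathrm{Tr}\,}
\def\rk{\mathrm{rk}\,}
\def\id{\mathrm{id}}
\def\vir{\mathrm{vir}}
\begin{document}
\title{Virtual Cycles of Ideal Monopoles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Quaternionic monopoles on a K\"ahler surface are described by two moduli spaces of stable pairs. For projective surfaces we extend this description across the Uhlenbeck boundary, as an identity of virtual cycles. In every rank and at every non-critical level, the gauge-theoretic virtual class of the compactified moduli space of $PU(r)$-monopoles is the push-forward of the algebraic virtual classes of two moduli schemes of torsion free pairs. The corresponding identity holds for instantons. Nothing is assumed about regularity or about the dimensions of the boundary strata. As an application we evaluate a link of a Seiberg-Witten stratum at arbitrary depth in the compactification.
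\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

In 1995 Okonek and Teleman proved that the irreducible quaternionic monopoles on a K\"ahler surface form two copies of a moduli space of stable pairs, glued along the instantons ([OT1], Theorem 7.3). Their theorem has since been extended to other determinants, to higher rank and to Gauduchon surfaces [T1], [LT], [Ze]. These results compare spaces of smooth solutions. Invariants, however, are computed on a cycle in the Uhlenbeck compactification, and the perturbations which define this cycle destroy the holomorphic description. The purpose of this paper is to identify the cycle.

Let $X$ be a projective surface with a Hodge metric, and $E$ a Hermitian bundle of rank $r\geq2$ with holomorphic determinant $L$. The quaternionic case is $r=2$, $L=K_X$. Fix the level $\|\Psi\|^2=c$ of the spinor and divide by the circle action. The resulting space of ideal monopoles is a disjoint union $\MM_c=\MM^+\sqcup\MM^-$, with one piece for each of the two branches. For $c$ outside a discrete set, perturbing the equations defines a homology class $[\MM_c]^\vir$. On the algebraic side there are projective moduli schemes $P^\pm$ of stable torsion free pairs, with virtual classes in the sense of [BF]. Taking double duals gives maps $\pi^\pm:P^\pm\to\MM^\pm$.

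Our main result (Theorem 7.3) is the identity
$$[\MM_c]^\vir=\pi^+_*[P^+]^\vir-(-1)^{\chi(E)}\,\pi^-_*[P^-]^\vir$$
in the integral homology of $\MM_c$. When $r$ and $\deg L$ are coprime we also show that the virtual class of the Donaldson-Uhlenbeck space is the push-forward of that of the Gieseker space, for every value of $c_2$.

For moduli spaces of smooth solutions, agreement of virtual classes was conjectured in [OT3], and the abelian case goes back to Brussee [Br]. There the two spaces are isomorphic and one compares two Fredholm problems. The compactified statement is of a different nature: $\pi^\pm$ is not injective, $\MM_c$ is not given by a Fredholm section, and its boundary strata can be larger than the virtual dimension. Kool, Manschot and Thomas have recently proposed, as a general principle, that the correct cycle on the Uhlenbeck space is the push-forward from the Gieseker space ([KMT], \S2.6). Our theorem proves this for the spaces above. The closest earlier results are the numerical comparisons for rank two instantons, which go through large $c_2$ and blow-up formulas [Li], [Mor], [GNY].

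The proof uses no gluing theory. We first achieve transversality with perturbations which satisfy the Bianchi identity and vanish near the bubbles. The perturbed monopoles are then still holomorphic near the bubbles, so that they can degenerate to sheaves. We write them as quotients of a fixed bundle; the kernels never bubble and solve a single Fredholm problem with compact solution space. This space maps with degree one to the perturbed Uhlenbeck space.

Perturbations which are switched off by concentrating curvature come from [D1] and [FL1]. Sections 5 and 6 are non-integrable versions of continuity and compactness theorems known for Hermitian-Einstein connections [Li], [Bu], [BTT], [GSTW], [Zh].

We do not treat the critical levels, or non-algebraic surfaces. In particular we do not compare the cycle of [KMT] with a gauge-theoretic one along the locus $\Psi=0$, where the two branches meet.

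\section{Monopoles and stable pairs}

Let $X$ be a smooth connected projective surface with a K\"ahler form representing $c_1(\OO(1))$. Fix a holomorphic line bundle $L$ with a metric $h_L$, and a Hermitian bundle $E$ of rank $r\geq2$ with $\det E=L$ and second Chern number $c_2$. A configuration consists of a unitary connection $A$ inducing the Chern connection of $L$, and a spinor $\Psi=\varphi+\alpha\in A^0(E)\oplus A^{02}(E)$. Configurations are of class $L^2_k$ for a fixed $k\geq4$. Our gauge group consists of the unitary automorphisms with \emph{constant} determinant, so it contains the circle which rotates $\Psi$.

Put $s(A,\varphi):=(F_A^{02},\db_A\varphi)\in A^{02}(\End_0E)\oplus A^{01}(E)$, and
$$d_1(a,f):=(\db_Aa,\ \db_Af+a\varphi)\ ,\qquad d_2(\xi,\eta):=\db_A\eta-\xi\varphi\ .$$
Then $d_1$ is the derivative of $s$, and $d_2s=0$. With suitably scaled inner products $d_2^*\alpha=(-\frac12(\alpha\bar\varphi)_0,\db_A^*\alpha)$, and the $PU(r)$-monopole equations at level $c>0$ read
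\begin{equation}\label{mon}
s+d_2^*\alpha=0\ ,\quad i\Lambda F_A^0+\tfrac12(\varphi\bar\varphi)_0-\tfrac12*(\alpha\bar\alpha)_0=0\ ,\quad\|\Psi\|^2=c\ .
\end{equation}

\begin{re}\label{dec}
Suppose $\varphi\not\equiv0$. Then $d_2$ is surjective, and $s+d_2^*\alpha\in\ker d_2$ implies $\alpha=0$.
\end{re}
Indeed, if $d_2^*\alpha=0$, then $\alpha$ vanishes where $\varphi\neq0$, hence everywhere by unique continuation. Thus the elliptic operator $d_2d_2^*$ is invertible.

A solution therefore has $\alpha=0$ or $\varphi=0$. Conjugation turns solutions of the second kind into solutions of the first kind for $E^\vee\otimes K_X$.

\begin{dt}
Put $\tau:=\frac1r(\deg L+\frac c{4\pi})$. The level $c$ is non-critical if neither $\tau$ nor the corresponding number for $E^\vee\otimes K_X$ is a fraction with denominator less than $r$. A pair $(F,\varphi)$, with $F$ torsion free of rank $r$ and $\varphi\in H^0(F)$, is stable if $\mu(F')<\tau$ for all $0\neq F'\subset F$, and $\mu(F/F')>\tau$ whenever $\varphi\in H^0(F')$ and $\rk F'<r$.
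\end{dt}

We fix a non-critical level, so that semistable pairs are stable. Comparing slopes gives:

\smallskip\noindent
(S) \emph{Let $f:F\to F'$ be a homomorphism between stable pairs with the same Chern classes. If $f\varphi=0$, then $f=0$; if $f\varphi=\varphi'$, then $f$ is an isomorphism.}
\smallskip

The stable pairs with determinant $L$ and second Chern number $c_2$ have a fine projective moduli scheme $P=P^+$. It carries a perfect obstruction theory with virtual tangent class
\begin{equation}\label{tan}
T=R\Gamma(F)-R\Hom(F,F)_0-\C
\end{equation}
([Lin], [Mo]). The rank $v$ of $T$ is $(2r-1)c_2$ plus a constant. We write $P^-$ for the scheme associated with $E^\vee\otimes K_X$.

We shall need the real equations for pairs $(\db,\varphi)$ which are not integrable. Call a metric $h$ admissible if $\det h$ is a constant multiple of $h_L$. Let $\mathrm{pr}$ be the $L^2$-projection onto endomorphisms of constant trace. For $\alpha=0$ the last two equations in (\ref{mon}) say that
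$$\m(h):=i\Lambda F_h^0+\tfrac12\mathrm{pr}(\varphi\bar\varphi^h)-\frac{c}{2r\mathrm{Vol}(X)}\,\id$$
vanishes. A Hermitian endomorphism $\zeta$ of constant trace, acting as an infinitesimal complex gauge transformation, changes $\m$ by
$$\Delta_\varphi\zeta:=\nabla^*\nabla\zeta+\tfrac12\mathrm{pr}(\zeta\varphi\bar\varphi+\varphi\bar\varphi\zeta)\ ,\qquad\langle\Delta_\varphi\zeta,\zeta\rangle=2\|\db\zeta\|^2+\|\zeta\varphi\|^2\ .$$
Let $\lambda_1$ be the infimum of $2\|\db\zeta\|^2+\|\zeta\varphi\|^2$ over all complex $\zeta$ of constant trace with $\|\zeta\|=1$. The pair is \emph{simple} if $\lambda_1>0$. We fix $p>4$ and use the following regularity statement.

\smallskip\noindent
(R) \emph{Suppose that on an open set $(\db_i,\varphi_i)$ converges in $L^2_k$, the metrics $h_i$ converge uniformly to a metric, and $\Lambda F_{h_i}$ is bounded. Then $h_i$ is locally bounded in $L^p_2$. If the $h_i$ are admissible and solve $\m=0$ or $\Lambda F^0=0$, they converge locally in $L^2_{k+1}$.}
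\smallskip

To see this, let $b$ be the logarithm of $h_i$ relative to a smooth metric close to the limit. Then $\Delta b=O(1+|\nabla b|^2)$. The quadratic term is absorbed by means of $\|\nabla b\|^2_{L^{2p}}\leq C\sup|b|\,\|b\|_{L^p_2}$, and the rest is elliptic bootstrapping.

\begin{lm}\label{newton}
Let $(\db,\varphi)$ be simple and $K$ an admissible metric.\\
i) One has $\sup|\Delta_\varphi^{-1}w|\leq C\|w\|_{L^p}$, where $C$ depends only on $X$, on $\sup|\varphi|$ and on a lower bound for $\lambda_1$.\\
ii) The equation $\m(h)=0$ has at most one solution. A solution persists, and varies smoothly, under small changes of the pair.\\
iii) Keep $K$ fixed and move the pair by the complex gauge transformations $g_t$ with $g_0=\id$ and $\dot g_tg_t^{-1}=-\Delta_{\varphi}^{-1}\m(K)$, the operator being that of the moved pair. Then $\m=(1-t)\m(K)$ along the path. The path reaches $t=1$ provided $g_t^{\pm1}$ stay uniformly bounded.
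\end{lm}
\begin{proof}
Kato's inequality gives $\Delta|\zeta|\leq|\Delta_\varphi\zeta|+C|\zeta|+C\|\zeta\|$, whence i). The function $t\mapsto\langle\m(e^{t\zeta}\cdot(\db,\varphi)),\zeta\rangle$ is strictly increasing for $\zeta\neq0$. This and the implicit function theorem give ii).

A bound on $g_t^{\pm1}$ bounds $\lambda_1$ from below, as one sees by conjugating $\zeta$ with $g_t$. By i), $g_t$ then converges uniformly at the end of its interval of existence. By (R) and elliptic estimates for $\Delta_\varphi$ it converges in $L^2_{k+1}$, so the path continues.
\end{proof}

\begin{pr}\label{KH}
A holomorphic pair $(F,\varphi)$ with $F$ locally free admits a solution of $\m(h)=0$ if and only if it is stable.
\end{pr}
\begin{proof}
We argue as in [OT1], \S6. A solution satisfies the vortex equation with a function as parameter, whose mean value corresponds to $\tau$. The pair is then $\tau$-polystable [OT2], hence stable.

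Conversely, a stable pair is simple by (S). Along the path of Lemma \ref{newton} one has $\Delta|\varphi|^2\leq C|\varphi|^2-(1-\frac1r)|\varphi|^4$, so $\varphi$ and $\Lambda F$ stay bounded. Under such a bound, Bradlow's main estimate for $\tau$-stable pairs [B] says that $\sup|\log K^{-1}h|\leq C_1M_{\varphi,\tau}(h)+C_2$, where $M_{\varphi,\tau}$ is his functional. On admissible metrics its gradient is a positive multiple of $\m$, so it decreases along the path. Hence the path reaches $t=1$.
\end{proof}

\section{The virtual class of the Uhlenbeck space}

An ideal configuration is the gauge class of a triple $(A,\Psi,x)$, where $x\in S^\ell X$ and $(A,\Psi)$ lives in the bundle with determinant $L$ and second Chern number $c_2-\ell$. Let $\II$ be the space of these. A neighbourhood of $(A,\Psi,x)$ is given by requiring weak closeness to the measure $|F_A|^2+8\pi^2x$, and $L^2_k$-closeness modulo gauge on a compact subset of $X\setminus x$. We stratify $\II$ by $\ell$ and by the multiplicities of $x$.

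The ideal solutions of (\ref{mon}) form a compact space $\MM_c=\MM^+\sqcup\MM^-$, with $\alpha=0$ on $\MM^+$ ([FL1], [T2], [Ze]). Proposition \ref{KH} defines maps $\pi^\pm:P^\pm\to\MM^\pm$. The map $\pi=\pi^+$ sends $(F,\varphi)$ to the monopole of $(F^{\vee\vee},\varphi)$ together with the cycle of $F^{\vee\vee}/F$.

A \emph{chart} consists of a centre $(A_0,\Psi_0,x_0)\in\MM_c$ and a finite union $B$ of small disjoint closed geodesic balls, possibly empty, whose interior contains $x_0$. Put $\Omega:=X\setminus\mathrm{int}\,B$. By Hartogs' theorem and (S), the centre has trivial stabilizer over $\Omega$. The Coulomb gauge with Neumann boundary condition therefore identifies the bundle of every nearby configuration with that of the centre, canonically over $\Omega$. The domain of the chart is a neighbourhood of the centre, as small as we wish, whose elements are $L^2_k$-close to the centre on a slightly larger set than $\Omega$.

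By a \emph{cut-off} we mean a continuous function $\chi\geq0$ on $\II$, smooth on the strata, with support in the domain of a chart. Cut-offs with arbitrarily small support are obtained from norms in the Coulomb gauge and integrals against the energy measure. A \emph{local term} is a product $\chi\cdot\vartheta$. Here $\vartheta$ is a bounded smooth function of the gauge-fixed configuration on $\Omega$. Its values are $L^2_k$-sections, vanishing on $B$, of the bundle in which the first two equations (\ref{mon}) take values.

\begin{dt}
A deformation is a smooth family of monopole equations at level $c$, parametrized by $t\geq0$ and equal to (\ref{mon}) for $t=0$. The Riemannian metric, the connection in $L$ and the usual coefficients of order zero may vary, and finitely many local terms may be added. The deformation is regular if, over some interval $0<t<t_0$, the parametrized equations are transverse on every stratum.
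\end{dt}

For small $t_0$ the ideal solutions with $t\leq t_0$ form a compact space, by the proof of the compactness theorem just quoted. Indeed, local terms and their first covariant derivatives are bounded, so the Weitzenb\"ock formula still bounds $\Psi$ and $F_A^+$. Along a sequence of solutions the local terms vanish near the points of concentration, so the removal of singularities is unaffected. Elsewhere they are bounded in $L^2_k$, which gives local $L^2_{k+1}$-bounds.

We orient the determinant line in the usual way, by deforming the linearization to the complex linear operator given by the complex structures of $X$ and $E$. The level equation and the circle together contribute a copy of $\C$. Homology will always mean Borel-Moore homology with integer coefficients.

Consider a regular deformation, and let $\overline\TT$ be its space of ideal solutions with $0<t<t_0$. The top stratum $\TT$ is an oriented manifold of dimension $2v+1$. The other strata have codimension at least $(4r-6)\ell\geq2$. Hence $[\TT]$ extends uniquely to a class $[\overline\TT]\in H_{2v+1}(\overline\TT)$.

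\begin{dt}
The virtual class $[\MM_c]^\vir\in H_{2v}(\MM_c)$ is the boundary of $[\overline\TT]$ at $t=0$, with the sign for which a product family gives the fundamental class.
\end{dt}

Thus the virtual class is homologous, within the family, to the fundamental cycle of the compactified moduli space at a generic small $t$. Regular deformations will be constructed in the next section.

\begin{pr}\label{indep}
The virtual class does not depend on the regular deformation.
\end{pr}
\begin{proof}
Join two regular deformations by a family with a second parameter $\lambda\in[0,1]$, and add $t\lambda(1-\lambda)\sum\chi_jw_j$. The cut-offs $\chi_j$ include all those already present, and their sum is positive on $\MM_c$. The $w_j$ range over the $L^2_k$-sections vanishing on $B_j$.

Consider a solution with $t\lambda(1-\lambda)\neq0$, and an element of the cokernel of the linearization with respect to all variables. It vanishes on each $\Omega_j$ with $\chi_j\neq0$. Since $d\chi_j=0$ where $\chi_j=0$, it annihilates the derivatives of all local terms, so it solves the adjoint differential equation. Its component along the level equation is zero because $\Psi\not\equiv0$ on $\Omega_j$. The remaining components vanish by unique continuation.

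For generic $w_j$ the two-parameter family is therefore transverse on all strata. Its fundamental class is a homology between the two classes $[\overline\TT]$. Taking boundaries at $t=0$ gives equality in $H_{2v}(\MM_c\times[0,1])=H_{2v}(\MM_c)$.
\end{proof}

\section{Closed perturbations}

From now on we work near $\MM^+$. The sheaves $F$ in $P$ and the holomorphic bundles $\hat E$ occurring in $\MM^+$ form bounded families. Fix $n$ so large that $F(n)$ and $\hat E(n)$ are globally generated and have no higher cohomology. We also require that $H^0(\hat E(n))$ surjects onto every quotient of $\hat E(n)$ of length at most $\ell+1$, where $\ell=c_2-c_2(\hat E)$. Put $N:=h^0(F(n))$, so that $h^0(\hat E(n))=N+\ell$; we may assume $N>r$.

\begin{lm}
At the centre of a chart, $d_2$ and $\db:A^{01}(\hat E(n))\to A^{02}(\hat E(n))$ have right inverses $R$ and $R'$ on the spaces of forms vanishing on $B$. They take values in forms vanishing on $B$, and are bounded from $L^2_l$ to $L^2_{l+1/2}$ for all $l\geq0$.
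\end{lm}
\begin{proof}
Let $\beta\in L^2_l$ vanish on $B$. The form $(\xi,\eta):=d_2^*(d_2d_2^*)^{-1}\beta$ lies in $L^2_{l+1}$ and is closed on $B$. On a strictly pseudoconvex ball, Kohn's solution operator for $\db$ gains half a derivative [FK]. We use it to solve first $\db a=\xi$ and then $\db f=\eta-a\varphi$ on $B$. Extend $(a,f)$ to $X$ by a linear extension operator, and put $R\beta:=(\xi,\eta)-d_1(a,f)$. The construction of $R'$ is the same, using $H^2(\hat E(n))=0$.
\end{proof}

For a configuration in the domain of the chart, $d_2$ and $\db$ differ over $\Omega$ from the operators at the centre by small terms $\delta$ and $\delta'$ of order zero. Let $Z$ be the space of smooth forms which vanish on $B$ and are $d_2$-closed at the centre. Define
\begin{equation}\label{iota}
\iota(w):=(1+R\delta)^{-1}w\quad(w\in Z)\ ,\qquad G:=R'(1+\delta'R')^{-1}\ .
\end{equation}
Then $d_2\iota(w)=0$ and $\db G=\id$. The form $\iota(w)=w-R\delta\iota(w)$ is bounded in $L^2_{k+1/2}$, and $G$ is bounded from $L^2_k$ to $L^2_{k+1/2}$. For a smooth configuration, $\iota$ maps $Z$ onto the space of all smooth $d_2$-closed forms vanishing on $B$. These definitions make sense whatever the determinant of the connection.

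\begin{lm}\label{nest}
There are finitely many charts, with cut-offs $\chi_j$, such that $\sum\chi_j>0$ on $\MM^+$, and such that $B_i\subset B_j$ or $B_j\subset B_i$ whenever the supports of $\chi_i$ and $\chi_j$ meet.
\end{lm}
\begin{proof}
Decompose $\MM^+$ according to $\ell$ and the number $\nu$ of distinct points of $x$. We treat the pieces by decreasing $\ell$, and for fixed $\ell$ by increasing $\nu$. At each step the part $\mathcal K$ of the piece which is not yet covered is compact.

Choose a maximal $\varepsilon$-separated set among the supports of the cycles in $\mathcal K$. Colour its elements so that any two at distance at most $2\varepsilon$ have different colours; the number of colours needed is bounded independently of $\varepsilon$. For an element $z$ of colour $a\geq1$, let $B_z$ be the union of the balls of radius $10^a\varepsilon$ around its points. Let $\mathcal K_z\subset\mathcal K$ be the compact set where the support of $x$ is within $\varepsilon$ of $z$.

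If $\mathcal K_z$ meets $\mathcal K_{z'}$, then $B_z$ and $B_{z'}$ are nested. If $\mathcal K_z$ meets the support of an earlier $\chi_i$, then $B_z\subset B_i$ for small $\varepsilon$, by compactness. Now cover each $\mathcal K_z$ by finitely many charts with $B=B_z$, whose supports are so close to $\mathcal K_z$ that no other intersections occur.
\end{proof}

Choose $w_j\in Z_j$, and replace the first equation in (\ref{mon}) by
\begin{equation}\label{closed}
s+d_2^*\alpha=(\xi,\eta):=\sum(\xi_j,\eta_j)\ ,\qquad(\xi_j,\eta_j):=t\chi_j\iota_j(w_j)\ .
\end{equation}
By Remark \ref{dec} the solutions near $\MM^+$ have $\alpha=0$. They satisfy $F^{02}_A=\xi$, $\db_A\varphi=\eta$ and $\m=0$, and they are smooth by bootstrapping. We also introduce the operator $Qu:=\sum G_j(\xi_ju)$ on sections of $E(n)$. For every configuration,
\begin{equation}\label{bianchi}
\db\eta=\xi\varphi\ ,\qquad\db(Qu)=\xi u\ .
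\end{equation}

\begin{pr}\label{reg}
For suitable $w_j$ the deformation (\ref{closed}) is regular near $\MM^+$.
\end{pr}
\begin{proof}
Let $w_j$ vary in the unit ball of a separable Banach space which is continuously and densely embedded in $Z_j$. By the Sard-Smale theorem it suffices to show that the linearization with respect to all variables is onto, at each solution with small $t>0$. Its range is closed. Variations of $\alpha$ give a complement of $\ker d_2$, and variations of $(A,\varphi)$ change $s-(\xi,\eta)$ by elements of $\ker d_2$. It is therefore enough to approximate a given smooth $z\in\ker d_2$ together with a given smooth variation of $\m$.

Let $B_j$ be the smallest of the sets $B_i$ with $\chi_i\neq0$. The perturbation and its derivative vanish on $B_j$. In particular $\db_A$ is integrable there, and has a holomorphic frame which is smooth up to the boundary [D2]. Solve $d_1b=z$ on $B_j$ and extend $b$ smoothly.

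Since the stabilizer is trivial, $\Delta_\varphi$ is invertible. Adding an infinitesimal complex gauge transformation to $b$, we thus obtain the given variation of $\m$ without changing $d_1b$ on $B_j$. The difference between $z$ and the variation of $s-(\xi,\eta)$ along $b$ is now smooth, closed, and zero on $B_j$. Hence it belongs to $\iota_j(Z_j)$, and is approximated by variations of $w_j$.
\end{proof}

We fix such $w_j$. In the rest of the paper $\TT$ and $\overline\TT$ refer to this deformation near $\MM^+$.

\section{Presentations}

Put $W:=\OO\oplus(\C^N\otimes\OO(-n))$. A point $(F,\varphi)$ of $P$ and a basis $u=(u_1,\dots,u_N)$ of $H^0(F(n))$ give an exact sequence
$$0\longrightarrow S\stackrel M\longrightarrow W\stackrel{(\varphi,u)}\longrightarrow F\longrightarrow0\ .$$
The kernel is locally free even if $F$ is not. Its underlying smooth bundle $S$ is independent of the point, and $\det S=\det W\otimes L^{-1}$.

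Consider all pairs $(\db_S^0,M)$, where $\db^0_S$ is an $L^2_k$-semiconnection in $S$ with this determinant and $M\in L^2_{k+1}(\Hom(S,W))$. We divide by $GL(N)$ and by the automorphisms of $S$ with constant determinant. The section $\sigma^0:=((\db^0_S)^2,\db M)$ takes values in the kernel of
$$d_2'(\sigma_1,\sigma_2):=\db\sigma_2+M\sigma_1\ .$$
Here $\sigma_1\in A^{02}(\End_0S)$ is of class $L^2_{k-1}$, and $\sigma_2\in A^{01}(\Hom(S,W))$ of class $L^2_k$.

\begin{pr}\label{quot}
A neighbourhood $\NN_0$ of $P$ in this quotient is a complex Hilbert manifold on which $d_2'$ is surjective. The section $\sigma^0$ of $\ker d_2'$ is holomorphic and Fredholm, its zero space is $P$, and its localized Euler class is $[P]^\vir$.
\end{pr}
\begin{proof}
Suppose that two sequences converge to presentations of points $F$, $F'$ of $P$, and are related by automorphisms $f_i$ of $S$ and $1\oplus g_i$ of $W$. Normalize the triples $(f_i,1,g_i)$. By ellipticity a subsequence has a limit $(f,\lambda,g)\neq0$, which induces a map $F\to F'$ sending $\varphi$ to $\lambda\varphi'$. If $\lambda=0$, then (S) gives $g=0$ and hence $f=0$. So $\lambda\neq0$, and the map is an isomorphism. Thus the action is free and locally proper along $P$, and distinct points of $P$ are separated. The slice theorem gives the first assertion.

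By Serre duality, an element of the cokernel of $d_2'$ at a point of $P$ is a map $\psi:W\to S\otimes K_X$ with $\psi M=\theta\,\id_S$ for some $\theta\in H^0(K_X)$. Then $\theta\,\id_W-M\psi$ descends to a map $F\to W\otimes K_X$ lifting $\theta\,\id_F$. Since $\Hom(F,K_X(-n))=0$, this map factors through the summand $K_X$. As $r\geq2$ and $\varphi\neq0$, we get first $\theta=0$ and then $\psi=0$.

Zeros of $\sigma^0$ near $P$, over any base, are flat families of presentations; as in [Mi] this identifies the zero space with $P$. The index class is
$$R\Hom(S,W)-R\Hom(S,S)_0-\C-\mathfrak{gl}(N)\ .$$
Substituting $S=W-F$ and $R\Hom(W,F)=R\Gamma(F)+\mathfrak{gl}(N)$, we find the class $T$ of (\ref{tan}). By [Br] the Euler class is the $v$-dimensional part of $c(T)^{-1}\cap c_F(P)$, where $c_F$ denotes Fulton's canonical class. By [Si], Theorem 4.6, so is $[P]^\vir$.
\end{proof}

To present non-integrable pairs we add two variables: a form $\Gamma\in A^{01}(\End W)$ of class $L^2_k$, and a Hermitian metric $\kappa$ on $\C^N$. Let $\NN\to\NN_0$ be the bundle of gauge classes $y=(\db^0_S,M,\Gamma,\kappa)$, and put
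$$\db_\Gamma:=\db_W+\Gamma\ ,\qquad\db_S:=\db_S^0+\frac{\tr\Gamma}{\rk S}\,\id\ .$$
With fixed metrics in $\OO$ and $\OO(-n)$, $\kappa$ defines a metric in $W$. Where $M$ is injective we have the quotient $q:W\to E_y:=W/MS$, its orthogonal splitting $\rho$, and the left inverse $M^+$ with $MM^+=1-\rho q$. We write $q=(\varphi_y,u_y)$ and $\db_y:=q\db_\Gamma\rho$.

\begin{dt}
Let $U\subset X$ be open. We call $y$ a $U$-presentation if $\db_\Gamma M=M\db_S$, if $\Gamma=0$ and $\db_S^2=0$ on $U$, and if $M$ is injective outside a finite subset of $U$.
\end{dt}

In this case $\det(E_y,\db_y)=L$, and over $U$ the cokernel of $M$ is a torsion free coherent sheaf. Its double dual extends $E_y$ to a bundle $\hat E_y$ on $X$. We denote by $x_y$ the cycle of $\hat E_y/\mathrm{coker}M$. Then $c_2(\hat E_y)=c_2-\deg x_y$.

\section{The vortex equation for presentations}

Call a $U$-presentation $y$ \emph{solvable} if $(\hat E_y,\varphi_y)$ is simple and admits a solution $h_y$ of $\m=0$. It then defines an ideal configuration $\Phi(y)\in\II$ with cycle $x_y$. Let $\kappa_y$ be the $L^2$-Gram matrix of $u_y$ with respect to $h_y$. Presentations of points of $P$ are solvable, and on them $\Phi=\pi$.

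\begin{pr}\label{cont}
Let $y_i\to y$ be $U$-presentations for one and the same $U$, with $y$ solvable. Then $y_i$ is solvable for large $i$. Moreover $h_{y_i}\to h_y$ locally in $L^2_{k+1}$ on $X\setminus x_y$, $\kappa_{y_i}\to\kappa_y$, and $\Phi(y_i)\to\Phi(y)$.
\end{pr}
\begin{proof}
On compact subsets of $X\setminus x_y$ we identify $E_{y_i}$ with $E_y$ by orthogonal projection in $W$, rescaled to have determinant one. The pairs then converge in $L^2_k$. Inside $U$ they converge smoothly, since there the $M_iS$ are holomorphic subbundles of $W$.

\smallskip\noindent
\underline{Step 1}: Approximate solutions.

Cut off the Taylor expansion of $h_y$ in holomorphic normal frames at the points of $x_y$. This gives admissible metrics $H$ which are projectively flat near $x_y$ and arbitrarily close to $h_y$ in $L^p_2$, with uniformly bounded curvature. Fix one of them, and small balls $B\subset U$ around $x_y$ on which it is projectively flat.

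By [D2] the Dirichlet problem for the equation $\Lambda F=0$ is solvable for any boundary metric. After a conformal change we obtain metrics $H_i$ in $\hat E_{y_i}|_B$ with
$$\Lambda F^0_{H_i}=0\ ,\qquad\det H_i=\det H\ ,\qquad H_i|_{\partial B}=H|_{\partial B}\ .$$
The maximum principle for holomorphic sections bounds $|q_i|_{H_i}$ on $B$. For large $i$ the bound is independent of $i$ and $H$.

We claim that $H_i\to H$ away from $x_y$. Put $f_i:=\log(\frac1r\tr H^{-1}H_i)$. This function is non-negative and vanishes on $\partial B$. Outside the balls $B_\varepsilon$ of radius $\varepsilon$ it satisfies $\Delta f_i\leq C|\Lambda F^0_{\db_i,H}|$, and the right hand side tends to zero.

The image of $q$ contains $\hat E_y$ multiplied by a power of the ideal of $x_y$. So $q$ has pointwise right inverses of norm $O(\varepsilon^{-a})$ on $\partial B_\varepsilon$, for some $a$. The bound on $|q_i|_{H_i}$ therefore gives $f_i\leq C|\log\varepsilon|$ on $\partial B_\varepsilon$ for large $i$. Comparison with the Green function yields
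$$\limsup_i f_i\leq C\,\frac{\varepsilon^2|\log\varepsilon|}{\mathrm{dist}(\cdot,x_y)^2}\ .$$
Letting $\varepsilon\to0$, we see that $f_i\to0$ locally uniformly. Since the determinants agree, the claim follows, and (R) improves the convergence in the interior.

Patch $H_i$ with $H$ on an annulus in $B$. The moment maps of the patched metrics are bounded and converge to $\m(H)$ off $x_y$, hence in $L^p$. A diagonal sequence now gives admissible metrics $K_i$ in $\hat E_{y_i}$ with the following properties: $\Lambda F_{K_i}$ and $|q_i|_{K_i}$ are uniformly bounded, $K_i\to h_y$ locally uniformly off $x_y$, and $\|\m(K_i)\|_{L^p}\to0$.

\smallskip\noindent
\underline{Step 2}: Exact solutions.

The numbers $\lambda_1(K_i)$ are bounded away from zero. Otherwise there are $\zeta_i$ of constant trace with $\|\zeta_i\|=1$ and $\|\db\zeta_i\|+\|\zeta_i\varphi_i\|\to0$. Since the mean curvatures are bounded, so are the norms $\|\nabla\zeta_i\|$, and hence the norms $\|\zeta_i\|_{L^4}$. No $L^2$-mass is therefore lost at $x_y$. A subsequence converges off $x_y$ to some $\zeta\neq0$ with $\db\zeta=0$ and $\zeta\varphi_y=0$. It extends by Hartogs' theorem, which contradicts the simplicity of $y$.

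Start the path of Lemma \ref{newton} at $K_i$. As long as $|g_t^{\pm1}|\leq2$, its speed is at most $C\|\m(K_i)\|_{L^p}$ in the uniform norm, with $C$ independent of $i$. For large $i$ it therefore reaches a solution $h_{y_i}$, and $K_i^{-1}h_{y_i}\to\id$ uniformly. Now (R) gives the convergence of the metrics. Since $|q_i|$ is bounded, the Gram matrices converge as well.

\smallskip\noindent
\underline{Step 3}: The energy measures.

The self-dual curvatures are bounded. The energy which concentrates at a point of $x_y$ is therefore $8\pi^2$ times the relative second Chern number of $\hat E_{y_i}$ and $\hat E_y$ on a small ball around it. The sheaves $\mathrm{coker}M_i$ and $\mathrm{coker}M$ have the same relative $K$-class, both being $W-S$. So this Chern number is the multiplicity of $x_y$ minus the degree of $x_{y_i}$ in the ball. This is the convergence of measures required in $\II$.
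\end{proof}

In particular $\pi$ is continuous. We embed $P$ in $\NN$ by $\Gamma=0$, $\kappa=\kappa_y$.

\section{Limits of perturbed monopoles}

We now show that every perturbed monopole has a presentation close to $P$. The local ingredient is the following.

\begin{lm}\label{pos}
Let $S_i$, $S$ be locally free subsheaves of a trivial bundle near a closed bidisc $V=D\times D$. Suppose that near $\partial V$ they are subbundles and $S_i\to S$. Then the relative second Chern number $c_2(S_i,S)$ is non-negative for large $i$. If it is zero, the $S_i$ have holomorphic frames on $V$ which converge, as vector valued functions, to a frame of $S$.
\end{lm}
\begin{proof}
Enlarge $D$ slightly, and write $\P^1=D\cup D_\infty$ with a thin annulus $I=D\cap D_\infty$. Let $e$ be a frame of $S$. On the Stein sets $D\times I$ and $I\times D$ the subbundle $S$ has holomorphic complements. Projecting along them gives frames $e_1$ and $e_2$ of $S_i$ on these sets, which tend to $e$.

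On $I\times I$ we have $e_1=e_2f$ with $f\to1$. Birkhoff factorization near the identity, in the second variable, gives $f=f_+f_-$ with $f_\pm\to1$. Here $f_+$ is holomorphic on $I\times D$, while $f_-$ is holomorphic on $I\times D_\infty$ and equal to $1$ on $I\times\{\infty\}$.

Extend $S_i$ over $D\times D_\infty$ by declaring $e_1$ to be a frame. Then $e':=e_2f_+=e_1f_-^{-1}$ is a frame over $I\times\P^1$, and we use it to extend over $D_\infty\times\P^1$. The result is a bundle $\tilde S$ on $\P^1\times\P^1$, trivial on $\{\infty\}\times\P^1$ and on $\P^1\times\{\infty\}$. Since $f_\pm$ are close to $1$, we have $c_2(\tilde S)=c_2(S_i,S)$.

The direct image of $\tilde S(0,-1)$ under the first projection vanishes. Its first higher direct image is a torsion sheaf of length $-\chi(\tilde S(0,-1))=c_2(\tilde S)$. Hence $c_2(\tilde S)\geq0$. In case of equality $\tilde S$ is trivial on all fibres, and $e'$ extends to a global frame. It converges to $e$ on $I\times D$, hence on $V$ by the maximum principle.
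\end{proof}

For a point of $\TT$, formula (\ref{bianchi}) shows that
\begin{equation}\label{cx}
A^0(E(n))\stackrel{\db_A-Q}\longrightarrow A^{01}(E(n))\stackrel{\db_A}\longrightarrow A^{02}(E(n))
\end{equation}
is a complex. Since $Q$ is compact, it is Fredholm with Euler characteristic $N$. An element of the cokernel of the last map vanishes on some $\Omega_j$, because of the existence of $G_j$, and therefore everywhere. Hence $h^0=N+h^1$.

Suppose $u$ is a basis of $H^0$ with $N$ elements, and $q=(\varphi,u)$ is surjective. Let $\kappa$ be the Gram matrix of $u$, and put $\Gamma:=\rho\circ\db q$. Then $q\db_\Gamma=\db_Aq$, so $\db_\Gamma$ restricts to a semiconnection in $\ker q$. We call the result the \emph{canonical presentation}.

\begin{pr}\label{lim}
Let $(A_i,\varphi_i,t_i)\in\TT$, with $t_i\to0$, converge to a point $(A,\varphi,x)$ of $\MM^+$. For large $i$ the complex (\ref{cx}) has $h^1=0$ and the canonical presentation $y_i$ exists. A subsequence of the $y_i$ converges in $\NN$ to a point of $P$ over $(A,\varphi,x)$.
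\end{pr}
\begin{proof}
We pass to subsequences freely. Let $\hat E$ be the limit bundle and $\ell=\deg x$. The perturbations vanish on a fixed neighbourhood of $x$.

Choose $N'$ orthonormal solutions of $\db_{A_i}u=Q_iu$, where $N'=N$ if $h^1=0$ and $N'=N+1$ otherwise. They converge locally in $L^2_{k+1}$ off $x$. Near $x$ they are holomorphic and the mean curvature is bounded, so they are uniformly bounded. The limits are therefore orthonormal elements of $H^0(\hat E(n))$. Together with $\varphi$ they generate a subsheaf $F\subset\hat E$. Since $h^0(\hat E(n))=N+\ell$, the choice of $n$ implies
\begin{equation}\label{len}
\mathrm{length}(\hat E/F)\leq\ell-(N'-N)\ .
\end{equation}

Take a small bidisc $V$ around a point of $x$ of multiplicity $\ell_V$. The maps $q_i$ and $q$ defined by these sections and by $\varphi_i$, $\varphi$ are holomorphic on $V$ and surjective near $\partial V$. Let $a_i$ and $a$ be the lengths of their cokernels in $V$. Their kernels $S_i$ and $S$ are reflexive, hence locally free. Additivity of Chern classes and Lemma \ref{pos} give
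$$0\leq c_2(S_i,S)=a-\ell_V-a_i\ .$$
Sum over the points of $x$ and compare with (\ref{len}). We find that $N'=N$, that $a_i=0$ and $c_2(S_i,S)=0$ in each bidisc, and that the cycle of $\hat E/F$ is exactly $x$. Thus $q_i$ is surjective for large $i$, and $(F,\varphi)$ is a point of $P$ over $(A,\varphi,x)$.

Identify $S$ with $\ker q_i$ by the frames of Lemma \ref{pos} on the bidiscs and by orthogonal projection outside, interpolating in between. Rescale by functions tending to $1$ so as to match the determinants. The resulting maps $M_i:S\to W$ converge in $L^2_{k+1}$. Furthermore $\Gamma_i\to0$ in $L^2_k$, and the induced semiconnections in $S$ converge in $L^2_k$.
\end{proof}

\section{Comparison of the virtual classes}

We need the Leray-Schauder version of the localized Euler class. Let $\Sigma$ be a smooth Fredholm section of a Hilbert bundle over a separable Hilbert manifold, with oriented determinant line. Let $\Theta$ be a continuous section which locally has relatively compact image. The zero set of $\Sigma-\Theta$ is locally compact, because Fredholm maps are locally proper.

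Schauder approximation and the Sard-Smale theorem give smooth sections $\Theta_\lambda$, $\lambda>0$, locally of finite rank and tending to $\Theta$, whose parametrized zero set is cut out transversally. The Euler class is the boundary at $\lambda=0$ of its fundamental class. Two-parameter families show that it is independent of the choices. They also show that it commutes with restriction to open sets and, for sections depending on $t\geq0$, with the boundary at $t=0$. For smooth sections it is the class of [Br].

For each $j$ choose a small closed neighbourhood $\NN_j\subset\NN$ of the compact set $\pi^{-1}(\mathrm{supp}\chi_j)$, on which $M$ is uniformly injective over $\Omega_j$. Multiply $M^+$ by a cut-off function of $|\bigwedge^{\rm top}M|^2/\|\bigwedge^{\rm top}M\|^2$, so that it is defined everywhere, and is unchanged over $\Omega_j$ for $y\in\NN_j$. Then
$$\sigma(y):=\left((\db_S^2-M^+\db_\Gamma^2M)_0\ ,\ \db_\Gamma M-M\db_S\right)$$
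is a smooth section over $\NN$, equal to $\sigma^0$ for $\Gamma=0$. Let $\Pi$ be a smooth family of projections onto the kernel of $d_2'$, now formed with $\db_S$ and $\db_\Gamma$.

Let $\HH$ be the set of those $y$ near $P$ for which $\sigma(y)=0$ and $\Gamma$ vanishes on
$$U_y:=\bigcap_{j:\,y\in\NN_j}\mathrm{int}\,B_j\ .$$
For $y'$ close to $y$ one has $U_{y'}\supset U_y$. Hence $\HH$ is closed. Its points near $y$ are $U_y$-presentations, because the degeneracy locus of $M$ is a compact analytic subset of a union of balls. So Proposition \ref{cont} applies. After shrinking $\NN$ around $P$, every point of $\HH$ is solvable, $\Phi:\HH\to\II$ is continuous, and $\Phi^{-1}(\mathrm{supp}\chi_j)\subset\mathrm{int}\,\NN_j$.

Using the Tietze-Dugundji theorem, we extend the following data continuously from $\HH$: the functions $\chi_j\circ\Phi$, to functions vanishing outside $\NN_j$; the admissible metrics $h_y|_{\Omega_j}$, over $\NN_j$; and the Gram matrices $\kappa_y$. After shrinking again, (\ref{iota}) and (\ref{closed}) define $\xi$, $\eta$ and $Q$ for every $y$ and $t$. Put
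$$\gamma:=(\eta,Qu_y)\in A^{01}(\Hom(W,E_y))\ .$$
By (\ref{bianchi}) we have $\db_y\gamma=\xi q$. Consider the equations
\begin{equation}\label{Y}
\Pi\sigma(y)=0\ ,\qquad\Gamma=\rho\gamma\ ,\qquad\log\kappa=\log\kappa_y\ ,
\end{equation}
where logarithms are taken relative to a smooth reference metric. The left hand sides form a smooth Fredholm section, oriented by the complex structure of $\NN_0$. The right hand sides are continuous, and $\rho\gamma$ is locally bounded in $L^2_{k+1/2}$. So the Euler class is defined. Let $Y$ be the set of solutions $(y,t)$ with $0\leq t\leq t_0$.

\begin{lm}\label{lemY}
For small $t_0$ the space $Y$ is compact. Its fibre over $t=0$ is $P$, with Euler class $[P]^\vir$. For $(y,t)\in Y$ one has $y\in\HH$, and $\Phi(y)$ is an ideal solution of the deformation (\ref{closed}) at $t$.
\end{lm}
\begin{proof}
The equation $\Gamma=\rho\gamma$ implies
$$q\db_\Gamma^2=\db_y\gamma=\xi q\ .$$
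Hence $\db_\Gamma^2$ preserves $MS$. Since $\xi$ is trace-free, $\tr(M^+\db_\Gamma^2M)=\tr\db_\Gamma^2=\tr\db_S^2$, so the subscript $0$ in the definition of $\sigma$ can be dropped. It follows that
$$d_2'\sigma=\db_\Gamma^2M-MM^+\db_\Gamma^2M=0\ .$$
Thus $\Pi\sigma=0$ implies $\sigma=0$, and $y\in\HH$. The extended data are therefore the genuine ones. Now $\db_yq=q\db_\Gamma$ gives
$$\db_y^2=\xi\ ,\qquad\db_y\varphi_y=\eta\ ,\qquad\db_yu_y=Qu_y\ ,$$
which proves the last assertion.

For $t=0$ the equations say that $\Gamma=0$, $\sigma^0=0$ and $\kappa=\kappa_y$. Deform $\kappa_y$ linearly to a nearby smooth section over $\NN_0$. The zero set remains a graph over $P$, so the Euler class is that of $\sigma^0$. It equals $[P]^\vir$ by Proposition \ref{quot}. Finally, the solution set is compact in a small closed neighbourhood of $P$, and for small $t$ it avoids the boundary of this neighbourhood.
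\end{proof}

Let $Y^\circ\subset Y$ be the open subset where $0<t<t_0$ and $x_y=0$. It is the preimage of $\TT$.

\begin{lm}\label{deg}
For small $t_0$, $\Phi:Y^\circ\to\TT$ is a homeomorphism which takes the Euler class to the fundamental class.
\end{lm}
\begin{proof}
By Proposition \ref{lim} and compactness, every point of $\TT$ with small $t$ has $h^1=0$ and a canonical presentation $y$ close to $P$. Moreover $y\in\NN_j$ whenever $\chi_j$ is non-zero at this point. Hence $y\in\HH$. By the uniqueness of $h_y$, $\Phi(y)$ is the given point, and $y$ solves (\ref{Y}). Conversely, for any $y\in Y^\circ$ the $N$ independent sections $u_y$ span the $H^0$ of (\ref{cx}), so $y$ is the canonical presentation of $\Phi(y)$. Thus $\Phi$ is a proper continuous bijection onto $\TT$.

Fix a point of $Y^\circ$. Near it $M$ is everywhere injective, so Lemma \ref{newton} ii) provides smooth extensions of $h_y$, $\kappa_y$ and $\chi_j\circ\Phi$. Interpolate linearly between the old and the new right hand sides of (\ref{Y}). This preserves the identity $\db_y\gamma=\xi q$, and hence the zero set. We may therefore assume that (\ref{Y}) is smooth near our point.

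The identities in the proof of Lemma \ref{lemY} can be differentiated. They turn a first order solution of (\ref{Y}) into a first order solution of (\ref{closed}). Since $h^1=0$, the basis $u_y$ extends along every first order solution of (\ref{closed}), uniquely up to $\mathfrak{gl}(N)$; so the canonical presentation gives the inverse. The two linearizations thus have isomorphic kernels. Both have index $2v+1$, and that of (\ref{closed}) is surjective. Hence (\ref{Y}) is transverse.

It remains to compare orientations. The identification of kernels uses only two choices. One is a splitting $\rho$ of $q$. The other is a triple $(\xi,\eta,Q)$ satisfying (\ref{bianchi}), attached to the complex gauge class of $(\db_y,\varphi_y)$. Both range over convex sets. Keeping their values at our point, deform them linearly to choices which are independent of $t$ and holomorphic in local slices. For $\rho$ take a fixed complement of $MS$. For the triple, correct the given values as in (\ref{iota}), using global right inverses of $d_2$ and $\db$.

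Along this homotopy both linearizations change by compact operators. After adding finitely many complex parameters to the perturbation they are surjective throughout, and their kernels are continuously identified. At the end, both operators and the identification are complex linear, apart from the free variable $t$ and the variable $\kappa$, which is eliminated by its own equation. The orientations agree there, and hence at the start.
\end{proof}

Suppose for a moment that $r$ and $\deg L$ are coprime. Then all ideal projectively anti-self-dual connections in $E$ are irreducible. Let $\overline{\mathcal D}$ be their moduli space modulo $SU(E)$; Section 2, without the spinor, defines $[\overline{\mathcal D}]^\vir$. Let $\mathcal G$ be the Gieseker moduli scheme of stable sheaves with rank $r$, determinant $L$ and second Chern number $c_2$, with its trace-free obstruction theory [Mo]. We can now prove the main result.

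\begin{thm}
Let $X$ be a smooth connected projective surface with a Hodge metric, and $E$ a Hermitian bundle of rank $r\geq2$ with holomorphic determinant $L$ and arbitrary $c_2$.\\
1. For every non-critical level $c$ the maps $\pi^\pm$ are continuous, and
$$[\MM_c]^\vir=\pi^+_*[P^+]^\vir-(-1)^{\chi(E)}\,\pi^-_*[P^-]^\vir\quad\hbox{in }H_{2v}(\MM_c,\mathbb Z)\ .$$
2. If $r$ and $\deg L$ are coprime, the map $\pi:\mathcal G\to\overline{\mathcal D}$ is continuous, and $[\overline{\mathcal D}]^\vir=\pi_*[\mathcal G]^\vir$ in integral homology.
\end{thm}
\begin{proof}
1. By Propositions \ref{indep} and \ref{reg} we may use the deformation (\ref{closed}) near $\MM^+$, and its conjugate near $\MM^-$. Let $e$ be the Euler class of (\ref{Y}) over $0<t<t_0$. The map $\Phi$ is proper. By Lemma \ref{deg}, the class $\Phi_*e\in H_{2v+1}(\overline\TT)$ restricts to $[\TT]$, so it equals $[\overline\TT]$. Take boundaries at $t=0$. By Lemma \ref{lemY}, the part of $[\MM_c]^\vir$ on $\MM^+$ is $\pi^+_*[P^+]^\vir$.

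The same argument applies to $E^\vee\otimes K_X$. Conjugation preserves the orientation of the anti-self-duality operator, is antilinear on the Dirac operator, which has index $\chi(E)$, and reverses the circle. This gives the sign $-(-1)^{\chi(E)}$.

2. Delete the spinor, the level equation and the summand $\OO$ of $W$, and take the endomorphisms $\zeta$ trace-free. Proposition \ref{KH} is replaced by the Kobayashi-Hitchin correspondence for stable bundles, and (S) by the fact that a non-zero map between two sheaves in $\mathcal G$ is an isomorphism. Now $d_2=0$ and $\iota(w)=w$. The Coulomb gauge of a chart is unique up to the centre of the gauge group, which acts trivially on $\xi$ and commutes with $G$. In Section 4 the group acts through its quotient by the scalars, and $\kappa$ is taken up to scale; the index class becomes $-R\Hom(F,F)_0$. The lower strata have codimension at least $(4r-4)\ell$. With these changes all the arguments above apply.
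\end{proof}

For quaternionic monopoles $E^\vee\otimes K_X\simeq E$. Hence $P^-=P^+$, and $\pi^-$ is the composition of $\pi^+$ with the involution of [OT1].

We close with an application. Let $r=2$ and $\deg L>0$. The Seiberg-Witten monopole $(\OO\oplus L,1)$ lies at the level $\tau=\deg L$, and gives a stratum $S^{c_2}X$ at depth $c_2$ in the compactified moduli space. For $\tau$ slightly smaller, $\MM^+$ is the link of this stratum. Pairings with such links were computed by gluing at depth one in [FL2]; for their general structure see [FL3]. Let $\nu\in H^2(\MM^+)$ be the first Chern class of the line bundle whose fibre consists of the constant multiples of the isomorphism $\det E\to L$.

\begin{co}
Let $r=2$, $c_2=m\geq0$ and $v=3m-\chi(K_X\otimes L)-1\geq0$. If $\max(\frac12\deg L,\deg L-1)<\tau<\deg L$, then
$$\int_{[\MM^+]^\vir}\nu^v=\int_{X^{[m]}}s_{2m}\left((K_X\otimes L)^{[m]}\right)\ ,$$
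the top Segre number of the tautological bundle on the Hilbert scheme of $m$ points.
\end{co}
\begin{proof}
In a stable pair the saturation of $\OO\varphi$ has degree less than $1$, so it is $\OO$. Hence $F$ is an extension
$$0\longrightarrow\OO\stackrel\varphi\longrightarrow F\longrightarrow J_Z\otimes L\longrightarrow0\ ,\qquad Z\in X^{[m]}\ .$$
It is stable precisely when no subsheaf $J_{Z'}\otimes L$ of the quotient lifts to $F$. Since $\Ext^1(J_Z/J_{Z'},\OO)=0$, this means that the extension does not split.

Represent the relative $R\Hom(J_Z\otimes L,\OO)$ by bundles $V^1\to V^2$ on $X^{[m]}$. Then $P$ is the zero scheme of the induced section of $V^2(1)$ on the bundle $\P(V^1)$ of lines (compare [GL]), and $\pi^*\nu=c_1(\OO(1))$. The class (\ref{tan}) is $T_{\P(V^1)}-V^2(1)$, so by [Si] $[P]^\vir$ is the localized top Chern class of $V^2(1)$. The theorem shows that the left hand side equals $\int_{X^{[m]}}c_{2m}(V^2-V^1)$. By duality, $V^1-V^2$ is the dual of $(K_X\otimes L)^{[m]}$ up to a trivial class.
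\end{proof}

These Segre numbers are known in closed form [MOP], [V]. The same spaces show how large the boundary can be. For $X=\P^2$, $L=\OO(6)$ and $m=6$, the virtual class has real dimension $14$. But five collinear points define a locally free stable pair with $c_2=5$, and adding one ideal point gives a boundary family of real dimension $18$.

\newpage
\centerline{\large\bf References}
\vspace{6mm}
\parindent0cm
\parskip4pt

[B] Bradlow, S.: {\it Special metrics and stability for holomorphic bundles with global sections}, J. Diff. Geom. 33 (1991)

[BF] Behrend, K.; Fantechi, B.: {\it The intrinsic normal cone}, Invent. Math. 128 (1997)

[Br] Brussee, R.: {\it The canonical class and the $C^\infty$ properties of K\"ahler surfaces}, New York J. Math. 2 (1996)

[Bu] Buchdahl, N.: {\it Sequences of stable bundles over compact complex surfaces}, J. Geom. Anal. 9 (1999)

[BTT] Buchdahl, N.; Teleman, A.; Toma, M.: {\it A continuity theorem for families of sheaves on complex surfaces}, J. Topology 10 (2017)

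[D1] Donaldson, S.: {\it The orientation of Yang-Mills moduli spaces and 4-manifold topology}, J. Diff. Geom. 26 (1987)

[D2] Donaldson, S.: {\it Boundary value problems for Yang-Mills fields}, J. Geom. Phys. 8 (1992)

[FK] Folland, G.; Kohn, J.: {\it The Neumann problem for the Cauchy-Riemann complex}, Ann. Math. Studies 75 (1972)

[FL1] Feehan, P.; Leness, T.: {\it PU(2) monopoles, I: Regularity, Uhlenbeck compactness, and transversality}, J. Diff. Geom. 49 (1998)

[FL2] Feehan, P.; Leness, T.: {\it SO(3) monopoles, level-one Seiberg-Witten moduli spaces, and Witten's conjecture in low degrees}, math/0106238

[FL3] Feehan, P.; Leness, T.: {\it An SO(3)-monopole cobordism formula relating Donaldson and Seiberg-Witten invariants}, Mem. AMS 256 (2018)

[GL] Goller, T.; Lin, Y.: {\it Rank-one sheaves and stable pairs on surfaces}, arXiv:1907.05180

[GNY] G\"ottsche, L.; Nakajima, H.; Yoshioka, K.: {\it Donaldson = Seiberg-Witten from Mochizuki's formula and instanton counting}, Publ. RIMS 47 (2011)

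[GSTW] Greb, D.; Sibley, B.; Toma, M.; Wentworth, R.: {\it Complex algebraic compactifications of the moduli space of Hermitian Yang-Mills connections on a projective manifold}, Geom. Topol. 25 (2021)

[KMT] Kool, M.; Manschot, J.; Thomas, R.: {\it A $(-2)$-shifted symplectic structure for the $PU(r)$ monopole equations}, arXiv:2612.15810

[Li] Li, J.: {\it Algebraic geometric interpretation of Donaldson's polynomial invariants}, J. Diff. Geom. 37 (1993)

[Lin] Lin, Y.: {\it Moduli spaces of stable pairs}, Pacific J. Math. 294 (2018)

[LT] L\"ubke, M.; Teleman, A.: {\it The universal Kobayashi-Hitchin correspondence on Hermitian manifolds}, Mem. AMS 183 (2006)

[MOP] Marian, A.; Oprea, D.; Pandharipande, R.: {\it The combinatorics of Lehn's conjecture}, J. Math. Soc. Japan 71 (2019)

[Mi] Miyajima, K.: {\it Kuranishi family of vector bundles and algebraic description of the moduli space of Einstein-Hermitian connections}, Publ. RIMS 25 (1989)

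[Mo] Mochizuki, T.: {\it Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer (2009)

[Mor] Morgan, J.: {\it Comparison of the Donaldson polynomial invariants with their algebro-geometric analogues}, Topology 32 (1993)

[OT1] Okonek, Ch.; Teleman, A.: {\it Quaternionic monopoles}, Comm. Math. Phys. 180 (1996)

[OT2] Okonek, Ch.; Teleman, A.: {\it The coupled Seiberg-Witten equations, vortices, and moduli spaces of stable pairs}, Internat. J. Math. 6 (1995)

[OT3] Okonek, Ch.; Teleman, A.: {\it Gauge theoretical Gromov-Witten invariants and virtual fundamental classes}, math/0301131

[Si] Siebert, B.: {\it Virtual fundamental classes, global normal cones and Fulton's canonical classes}, in: Frobenius manifolds, Vieweg (2004)

[T1] Teleman, A.: {\it Non-abelian Seiberg-Witten theory and stable oriented pairs}, Internat. J. Math. 8 (1997)

[T2] Teleman, A.: {\it Moduli spaces of PU(2)-monopoles}, Asian J. Math. 4 (2000)

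[V] Voisin, C.: {\it Segre classes of tautological bundles on Hilbert schemes of surfaces}, Algebr. Geom. 6 (2019)

[Ze] Zentner, R.: {\it On higher rank instantons and the monopole cobordism program}, Quart. J. Math. 63 (2012)

[Zh] Zhou, K.: {\it Algebraic limits of Hermitian-Yang-Mills connections on K\"ahler surfaces}, arXiv:2610.01221

\end{document}
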